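# Exact and safe control of the multidimensional Stefan problem, and its sharp minimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the classical two-phase Stefan problem, without surface tension, in a periodic slab of any dimension $d\ge2$. We prove that a heater on one wall can steer every weak initial state exactly, in finite time, to the steady state with a prescribed flat or nearly flat analytic interface. The control is smooth and keeps the heated wall above the melting point. Unlike in one dimension, local controllability has a positive minimal time, which we compute exactly for the nonlinear system. For the one-phase model, we show that safe regulation to a flat setpoint fails in dimension $d\ge 2$, even asymptotically.

## 1. Introduction

### 1.1 The model

Let $n=d-1\ge1$, $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$ and $\Omega=\mathbb T^n\times(-\ell,L)$, with points $(x,y)$. Fix $c_\pm,\kappa>0$. Put $B(u)=c_-u$ for $u<0$ and $B(u)=c_+u+\kappa$ for $u>0$. Let $\beta$ be the continuous inverse of $B$, equal to $0$ on $[0,\kappa]$. The enthalpy $h$ and the temperature $u$ satisfy

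$$h_t=\Delta u,\qquad u=\beta(h),\qquad u|_{y=-\ell}=-\ell,\qquad u|_{y=L}=L+g(x,t).\tag{1}$$

The liquid is $\{u>0\}$, the solid is $\{u<0\}$, and $g$ is the control. For $g=0$ the steady state is $u^*=y$, $h^*=B(y)$.

This normalization covers all material constants, every subfreezing temperature of the cold wall, and every flat setpoint. To obtain it, multiply the temperature in each phase (measured from the melting point) by the conductivity, and divide by the steady heat flux $q$. Then $\kappa$ is the latent heat per unit volume divided by $q$.

We use the following standard facts [10, 11]. Let $\|\cdot\|_{-1}$ be the norm dual to $\|\nabla\varphi\|_{L^2}$ on $H_0^1(\Omega)$.

- For $h_0\in H^{-1}$ and bounded wall temperatures, there is a unique weak solution $h\in L^2_tL^2\cap C_tH^{-1}$.
- Ordered initial data and wall temperatures give ordered solutions.
- Two solutions with the same wall temperatures, and with added sources $f,\bar f\in L^2_tH^{-1}$, satisfy

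$$\tfrac12\tfrac{d}{dt}\|h-\bar h\|_{-1}^2=-\int_\Omega(h-\bar h)(u-\bar u)+(f-\bar f,h-\bar h)_{-1}.\tag{2}$$

### 1.2 Previous results

In one dimension, Koga and Krstic [1] regulate the interface to a setpoint through actuator dynamics. They do so *safely*: the heat flux stays nonnegative and no solid islands form. Their two-phase, higher-order and tracking results [2] are also one-dimensional. Exact controllability in one dimension is studied in [3, 4, 5].

In higher dimensions, the strongest result I know is that of Geshkovski and Maity [6]. They prove local null controllability of the two-dimensional one-phase problem *with surface tension*, and leave the classical case open. Demarque and Fernández-Cara [7] control the temperature but not the interface, for a regularized Stefan law. Barbu [8] treats a regularized mushy-region model, and records as open the problem of steering the sharp two-phase interface to a given surface. Two-dimensional feedback is studied numerically in [9].

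To my knowledge, no exact controllability theorem for both the temperature and the interface of the classical problem was known for $d\ge2$, even locally.

### 1.3 New results

Set
$$T_*=\kappa L/2 .$$

**Theorem 1 (exact and safe control).** *Let $T>T_*$, $R>L$, $\varepsilon>0$ and $j\in\mathbb N$. There is $\delta>0$ with the following property. Suppose that $\|h_0-h^*\|_{-1}\le\delta$, and that $\rho^\sharp=\sum_k\rho_k^\sharp e^{ik\cdot x}$ is real with $\sum_k|\rho_k^\sharp|e^{R|k|}\le\delta$. Then there is a control $g\in C^\infty$ such that:*

1. *for $t\ge T$, the solution is the steady state with interface $y=\rho^\sharp(x)$;*
2. *$g=0$ for $t\le T_*$, and $\|g\|_{C^j}\le\varepsilon$;*
3. *$|\nabla(u-y)|\le\varepsilon$ for $t\ge\varepsilon$.*

*For **arbitrary** $h_0\in H^{-1}$, the same holds after waiting with $g=0$ for a time $C\log(2+\|h_0-h^*\|_{-1})$.*

The initial state may contain mushy regions and phases of any topology. For small $\varepsilon$, item 2 keeps the heated wall above the melting point at all times. Item 3 gives a positive heat flux and a single graph interface, so the control creates no islands.

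Since $g$ is smooth and starts from rest, it can be produced through any chain of integrators, as in [1]. Analyticity of the target is necessary, because steady temperatures are harmonic. For the same reason, a steady state is determined by its interface.

**Theorem 2 (the time is sharp).** *Let $0<T<T_*$. There are $\varepsilon>0$ and a sequence of initial states $B(u_0^N)$, none of which can be steered to $h^*$ at time $T$ by a control with $\|g\|_{L^\infty}\le\varepsilon$. Their interfaces, and the functions $u_0^N-y$ on each phase, tend to $0$ in every $C^j$.*

The value of $T_*$ has a simple explanation. A ripple of wave number $k$ decays like $e^{-2|k|t/\kappa}$, while the heater reaches it with attenuation $e^{-|k|L}$. A similar balance produces the minimal time of the linear Grushin equation [17].

The cold wall is essential. The last result concerns the multidimensional version of the one-phase model of [1].

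**Theorem 3 (one-phase obstruction).** *In (1), take instead the wall temperatures $u|_{y=-\ell}=0$ and $u|_{y=L}=g\ge0$, with $g$ locally bounded. Let $h_0=\kappa\mathbf 1_{\{y>s+a\cos Nx_1\}}$, where $N\ge1$ is an integer and $0<s-a<s+a<L$. If*
$$a>\frac{NL^2}{\sinh N(L-s)},$$
*then no such control gives $h(t)\to\kappa\mathbf 1_{\{y>0\}}$ in $L^1$ as $t\to\infty$.*

For $a=0$, the controller of [1] achieves this convergence. An exponentially small ripple defeats every safe controller.

The controls in Theorem 1 are open-loop and act on a whole wall. I do not treat other geometries, the case $T=T_*$, or large controls when $T<T_*$.

**Conventions.** Constants $C,c>0$ may depend on fixed parameters, but not on data or frequencies. Fix $\bar T=\max(T,T_*)+1$ and $\chi\in C_c^\infty(\mathbb R)$ with $\chi=1$ on $[-1,\bar T]$. Fix a smooth nondecreasing function $\theta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

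## 2. Small classical solutions

### 2.1 Temperature as a coordinate

We use the classical hodograph transform (see [11]). Let $v(x,z,t)$ be Lipschitz with $|\nabla v|\le\frac12$, where $\nabla=(\nabla_x,\partial_z)$. Define
$$\Psi_t(x,z)=(x,z+v),\qquad u(\Psi_t(x,z),t)=z,\qquad h=B(u).$$
The interface is $y=\rho(x,t):=v(x,0,t)$. Let $m=B'=c_\pm\,dz+\kappa\delta_0$, and put
$$\mathcal N(U)=-\frac{U\cdot U}{1+U_{n+1}},\qquad Q=v_z+\mathcal N(\nabla v)=1-\frac{1+|\nabla_xv|^2}{1+v_z}.$$
We have $(\nabla_xu,u_y,u_t)=(-\nabla_xv,1,-v_t)/(1+v_z)$. For a test function $\varphi$ and $\tilde\varphi=\varphi\circ\Psi_t$, changing variables gives

$$h_t\varphi\,dy=-v_t\tilde\varphi\,dm,\qquad \nabla u\cdot\nabla\varphi\,dy=\big(-\nabla_xv\cdot\nabla_x\tilde\varphi+(1-Q)\tilde\varphi_z\big)dz.\tag{3}$$

Consequently the equation

$$m v_t-\Delta v=\partial_z\big(\mathcal N(\nabla v)+\Phi\big)\tag{4}$$

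implies

$$h_t=\Delta u-\partial_y[\Phi(x,u,t)].\tag{5}$$

### 2.2 A resolvent estimate

Let $E$ be the space of functions that are continuous on each of $[-\ell,0]$ and $[0,L]$, with a jump allowed at $0$ and with the supremum norm. Put $Mw(z)=\int_{-\ell}^zw\,dm$ and $\nu=1+|k|+|\tau|^{1/2}$, for $k\in\mathbb Z^n$ and $\tau\in\mathbb R$.

**Lemma 4.** *Let $b\ge0$, and let $\Sigma\subset[0,\infty)\setminus\{2/\kappa\}$ be compact with $b\max\Sigma<1$. There are $K,C$ with the following property. Let $p=i\tau-a$, where either $a=0$, or $|k|\ge K$ and $a/|k|\in\Sigma$. For $F\in E$, the problem*
$$(|k|^2+pm)v-v''=F',\qquad v(-\ell)=v(L)=0$$
*has a unique solution, and*
$$\|e^{-abz}(|v'|+\nu|v|)\|_\infty\le C\|e^{-abz}F\|_\infty .$$
*If $a=0$, then also $\|pMv\|_\infty\le C\|F\|_\infty$.*

*Proof.* Suppose first that $a=0$ and $\nu$ is bounded. Lax–Milgram bounds $v$ in $H^1_0$, and the equation then bounds the total variation of $v'+F$. This gives the claims.

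Now let $\nu$ be large, and put $\mu_\pm=(|k|^2+c_\pm p)^{1/2}$. We have $\operatorname{Re}\mu_\pm\ge\max\{|\mu_\pm|/\sqrt2,\,(|k|^2-c_\pm a)^{1/2}\}$. Since $b\max\Sigma<1$, it follows that
$$\operatorname{Re}\mu_\pm-ab\ge c\nu,\qquad |\mu_\pm|\le C\nu .$$
On each of the two subintervals $(z_0,z_1)$, the Dirichlet Green function of $\mu^2-\partial_z^2$ is
$$\Gamma(z,z')=\frac{\sinh\mu(\min(z,z')-z_0)\,\sinh\mu(z_1-\max(z,z'))}{\mu\sinh\mu(z_1-z_0)}.$$
Off the diagonal, $\nu|\Gamma_{z'}|+|\Gamma_{zz'}|\le C\nu e^{-\operatorname{Re}\mu|z-z'|}$. The Dirichlet solution is $w=-\int\Gamma_{z'}F\,dz'$, and $w'=-F-\int_{z'\ne z}\Gamma_{zz'}F\,dz'$. So $w$ satisfies the claimed weighted bound.

Let $G$ solve $G''=\mu_\pm^2G$ on each side, with $G(0)=1$ and $G(-\ell)=G(L)=0$. Then $|G'|+\nu|G|\le C\nu e^{-\operatorname{Re}\mu|z|}$. Any solution has the form $v=w+v(0)G$. Testing with $G$ shows that this function is a solution exactly when
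$$D\,v(0)=-\int FG',\qquad D=\kappa p+\mu_+\coth(\mu_+L)+\mu_-\coth(\mu_-\ell).$$
Since $|\mu_\pm-|k||\le|c_\pm p|^{1/2}$,

$$D=\kappa p+2|k|+O(1+|p|^{1/2}).\tag{6}$$

As $2/\kappa\notin\Sigma$, we get $|D|\ge c(1+|k|+|\tau|)$. Also $|\int FG'|\le C\|e^{-abz}F\|_\infty$. This proves the weighted estimate and bounds $pv(0)$.

Finally, on each side $pv=p\mu^{-2}(v'+F)'$, and $|p\mu^{-2}|\le C$. Integrating bounds $pMv$. ∎

### 2.3 Wiener algebras

Let $A$ be the Banach algebra of functions $f(z,t)=\int e^{i\tau t}\hat f(z,\tau)\,d\tau$, with norm $|f|_A=\int\|\hat f(\cdot,\tau)\|_E\,d\tau$. For $F=\sum_kF_k(z,t)e^{ik\cdot x}$ and $s\ge1$, set
$$\|F\|_{X^s}=\sum_k\int(1+|k|+|\tau|)^s\|\hat F_k(\cdot,\tau)\|_E\,d\tau,\qquad X=X^1 .$$
These spaces are also Banach algebras. By Lemma 4, the problem $mv_t-\Delta v=F_z$, with $v=0$ at both walls, has a solution $v=\mathcal SF$ satisfying
$$\|v\|_{X^s}+\|\nabla v\|_{X^s}+\|Mv_t\|_{X^s}\le C\|F\|_{X^s}.$$

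The operator $\mathcal S$ preserves real functions. It is also *causal*: if $F=0$ for $t\le t_0$, then $v=0$ there. Indeed, $\int|v_k|^2dm$ is nonincreasing for $t\le t_0$, and it tends to $0$ as $t\to-\infty$.

For $\Phi$ small in $X^s$, Picard iteration gives a unique small solution of

$$F=\mathcal N(\chi\nabla\mathcal SF)+\Phi.\tag{7}$$

Write $v[\Phi]=\mathcal SF$, and let $h[\Phi]$ be the corresponding enthalpy when $\Phi$ is real. The map $\Phi\mapsto(v,\nabla v)$ is Lipschitz in $X^s$, vanishes at $0$, and is causal. We always take $\Phi$ so small that $|\nabla v|,|v_t|\le\frac12$. On $[-1,\bar T]$, the function $h[\Phi]$ solves (5) with $g=0$.

## 3. Weak solutions near $h^*$ become classical

That flat free boundaries are smooth is a principle due to Athanasopoulos, Caffarelli and Salsa [12]. We need a quantitative version that assumes smallness only in $H^{-1}$. We prove it by forcing a classical solution until it catches the weak one in finite time. The idea is related to determining modes [13].

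Put $\|w\|_Z^2=\int_{\mathbb T^n}(\int|w|\,dy)^2dx$.

**Lemma 5.** *If $\bar h=B(\bar u)$ is a time slice of some $h[\Phi]$, and $h\in L^2$ with $u=\beta(h)$, then*
$$\int_\Omega(h-\bar h)(u-\bar u)\ge c\big(\|u-\bar u\|_{L^2}^2+\|h-\bar h\|_Z^2\big).$$

*Proof.* Write $h=c_\pm u+\kappa\omega$, where $\omega\in[0,1]$ is the liquid fraction, and do the same for $\bar h$. Where $\omega\ne\bar\omega$ we have $u\bar u\le0$. Hence
$$(h-\bar h)(u-\bar u)\ge c|u-\bar u|^2+\kappa|\omega-\bar\omega||\bar u|.$$
Now $|\bar u|\ge\frac12|y-\rho(x)|$. Every $f$ with $0\le f\le1$ satisfies $\int f|y-\rho|\,dy\ge\frac14(\int f\,dy)^2$. Apply this to $f=|\omega-\bar\omega|$ and integrate in $x$. ∎

Expand $w$ in the basis $e^{ik\cdot x}\sin\frac{l\pi(y+\ell)}{L+\ell}$, and let $P_\Lambda$ keep the modes with $|k|,l\le\Lambda$. For each $l$, Parseval's identity in $x$ gives $\sum_k|w_{k,l}|^2\le C\|w\|_Z^2$. Summing over $l$, we obtain for $\Lambda\ge1$

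$$\|w\|_{-1}\le C\|w\|_Z,\qquad \|w-P_\Lambda w\|_{-1}\le C\Lambda^{-1/2}\|w\|_Z,\qquad \|P_\Lambda w\|_{L^2}\le C\Lambda^{1/2}\|w\|_Z.\tag{8}$$

By (2), Lemma 5 and (8), every solution with $g=0$ satisfies $\|h(t)-h^*\|_{-1}\le e^{-ct}\|h_0-h^*\|_{-1}$. So the global assertion of Theorem 1 follows from the local one.

**Proposition 6.** *Let $0<t_1<\bar T$ and $g=0$. If $E_0=\|h_0-h^*\|_{-1}$ is small enough, there is a real $\Phi$ supported in $0\le t\le t_1$, with $\|\Phi\|_X\le CE_0$, such that $h=h[\Phi]$ on $[t_1,\bar T]$.*

*Proof.* Put $s_j=t_1(1-2^{-j})$ and $d_j=(s_{j+1}-s_j)/2$. Starting from $\Phi^0=0$, we construct small sources $\Phi^j$ supported in $[0,s_j]$. Let $E_j=\|(h-h[\Phi^j])(s_j)\|_{-1}$. In the inductive step, $\Lambda\ge\max(1,d_j^{-1/2})$ is a parameter, and constants are independent of $j$ and $\Lambda$.

*The correction.* By (2) and Lemma 5, there is $t'\in[s_j,s_j+d_j]$ at which $w=(h-h[\Phi^j])(t')$ lies in $L^2$ and satisfies
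$$\|w\|_Z\le Z_j:=Cd_j^{-1/2}E_j .$$
Let $\Psi$ be the map $\Psi_{t'}$ associated with $v[\Phi^j]$. Define the push-forward by $\langle\Psi_\#\phi,\varphi\rangle=\langle\phi,\varphi\circ\Psi\rangle$. It is uniformly bounded on $L^2$ and on $H^{-1}$, and it preserves the $Z$-norm.

Write $w=\Psi_\#\tilde w$, and set $\phi=P_\Lambda\tilde w$ and $W=\Psi_\#\phi$. By (8),
$$\|w-W\|_{-1}\le C\Lambda^{-1/2}Z_j,\qquad \|\phi\|_{L^2}+\|W\|_{L^2}\le C\Lambda^{1/2}Z_j .$$
With $\Theta(t)=\theta(\Lambda^2(t-t'))$, define
$$\Phi^{j+1}=\Phi^j-\Theta'(t)\int_{-\ell}^z\phi\,dz' .$$
The function $\phi$ has $O(\Lambda^{n+1})$ coefficients, each of size $O(Z_j)$. The time factor contributes $O(\Lambda^4)$ to the $X$-norm. Hence

$$\|\Phi^{j+1}-\Phi^j\|_X\le C\Lambda^{n+6}E_j.\tag{9}$$

*Its effect.* Let $\bar h=h[\Phi^{j+1}]$, with associated maps $\Psi_t$. By causality, $\Psi_{t'}=\Psi$. On $[t',t'+\Lambda^{-2}]$, equation (5) reads
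$$\bar h_t=\Delta\bar u+\Theta'\,(\Psi_t)_\#\phi .$$
Since $|\varphi\circ\Psi_t-\varphi\circ\Psi|\le|t-t'|^{1/2}\|\varphi_y(x,\cdot)\|_{L^2}$, on this interval
$$\|(\Psi_t)_\#\phi-W\|_{-1}\le C\Lambda^{-1}\|\phi\|_{L^2}\le C\Lambda^{-1/2}Z_j .$$
The function $\xi=h-\bar h-(1-\Theta)W$ satisfies
$$\xi(t')=w-W,\qquad \xi_t=\Delta(u-\bar u)+\Theta'\,(W-(\Psi_t)_\#\phi).$$
As in (2), and using Lemma 5,
$$\tfrac12\tfrac d{dt}\|\xi\|_{-1}^2\le-c\|u-\bar u\|_{L^2}^2+\|W\|_{L^2}\|u-\bar u\|_{L^2}+C\Theta'\Lambda^{-1/2}Z_j\|\xi\|_{-1}.$$
The first two terms on the right sum to at most $C\Lambda Z_j^2$. Integrating over a time $\Lambda^{-2}$ gives $\sup\|\xi\|_{-1}\le C\Lambda^{-1/2}Z_j$.

At the end of this interval $\xi=h-\bar h$, and afterwards $\|h-\bar h\|_{-1}$ does not increase. Therefore
$$E_{j+1}\le C(\Lambda d_j)^{-1/2}E_j .$$

*Convergence.* Take $\Lambda=\Lambda_08^j$ with $\Lambda_0$ large. Then $E_{j+1}\le2^{-j-1}E_j$, so $E_j\le2^{-j^2/2}E_0$. The bounds (9) sum to at most $CE_0$. For small $E_0$, this keeps every $\Phi^j$ small, which closes the induction, and it gives a limit $\Phi$ in $X$.

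On $[t_1,\bar T]$ we have $\|h-h[\Phi^j]\|_{-1}\le E_j\to0$. Thus $h=h[\Phi]$ there. ∎

## 4. The radius of analyticity

Fix $\psi=t-bz-t_0$ with $b\ge0$. For $f\in A$ supported in a fixed bounded time interval, we use three facts.

- **(W1)** The map $\zeta\mapsto e^{\zeta\psi}f$ is entire, and $|e^{\zeta\psi}f|_A\le e^{C|\zeta|}|f|_A$. Indeed, $\psi$ agrees with an element of $A$ on the support of $f$.
- **(W2)** The function $a\mapsto|e^{a\psi}f|_A$ is log-convex. This is the three-lines theorem, since multiplication by $e^{i\xi\psi}$ is an isometry for real $\xi$.
- **(W3)** If $\psi\le0$ on the support of $f$, then $|e^{a\psi}f|_A\le|f|_A$ for $a>0$. This holds because $|e^{-a|\psi|}|_A=1$.

For a subadditive function $\phi:\mathbb Z^n\to[0,\infty)$, put
$$[F]_\phi=\sum_k\max_{0\le a\le\phi(k)}|e^{a\psi}F_k|_A .$$
This norm is submultiplicative, since any $a\le\phi(k+l)$ splits as $a_1+a_2$ with $0\le a_1\le\phi(k)$ and $0\le a_2\le\phi(l)$. We write $[F]_\sigma$ when $\phi(k)=\sigma|k|$. Such norms, without the tilt $b$, appear in Duchon and Robert [14].

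**Proposition 7.** *Let $0\le\sigma<\sigma'$ with $b\sigma'<1$. Let $\Phi$ be small in $X$ and compactly supported in time. Put $v=v[\Phi]$ and $U=\chi\nabla v$. Assume one of the following:*

*(a) $\sigma'<2/\kappa$;*

*(b) $\sigma>2/\kappa$, and $v$ is compactly supported in time.*

*If $[U]_\sigma+[\Phi]_{\sigma'}$ is small enough, then $[U]_{\sigma'}\le C([U]_\sigma+[\Phi]_{\sigma'})$.*

*Proof.* The function $F=\mathcal N(U)+\Phi$ is compactly supported in time. We claim that

$$|e^{a\psi}(\nabla\mathcal SF)_k|_A\le C|e^{a\psi}F_k|_A\qquad\text{for }|k|\ge K,\quad \sigma|k|\le a\le\sigma'|k|.\tag{10}$$

It suffices to show that the Fourier transform of $e^{at}v_k$ is the solution given by Lemma 4 at $p=i\tau-a$. In case (b), this follows by transforming the equation, since $v$ has compact support.

In case (a), apply Lemma 4 with $\Sigma=[0,\sigma']$. The solution operator is holomorphic and bounded on the strip $-\sigma'|k|\le\operatorname{Re}p\le0$. The transform of $F_k$ is entire and tends to zero at infinity in this strip. Shifting the contour in the inversion formula proves the claim. In this case (10) holds for every $F\in X$ compactly supported in time.

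For $J\ge0$, let
$$\phi_J(k)=\sigma|k|+(\sigma'-\sigma)\min(|k|,J),\qquad n_J=[U]_{\phi_J}.$$
The function $\phi_J$ is subadditive. By (W1), $n_J$ is finite and continuous in $J$, and $n_0=[U]_\sigma$.

By (W2), only the values $a=0$ and $a=\phi_J(k)$ matter in $n_J$. Use (W1) for $|k|<K$ and (10) for $|k|\ge K$. As long as $n_J\le\frac12$, we obtain
$$n_J\le C[U]_0+C[F]_{\phi_J}\le C\big([U]_\sigma+[\Phi]_{\sigma'}\big)+Cn_J^2,$$
with $C\ge1$ independent of $J$. By continuity, $n_J\le2C([U]_\sigma+[\Phi]_{\sigma'})$ for all $J$. Let $J\to\infty$. ∎

## 5. Proof of Theorem 1

The heat flux at the *uncontrolled* wall determines the whole solution. We show that this flux becomes very regular, splice it with the flux of the target, and solve sideways to find the control. Splicing with Gevrey cutoffs is the method of Guo and Littman and of the flatness approach [5, 16].

Decreasing $R$, we may assume that $L<R<2T/\kappa$ and $\sum_k(1+|k|)|\rho^\sharp_k|e^{R|k|}\le C\delta$. Choose $\sigma<2/\kappa$ and times $0<t_1<t_2<t_3<t_4<T$ with
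$$t_1\le\varepsilon,\qquad \sigma(t_2-t_1)=R .$$
In particular $t_2>T_*$.

Let $h$ be the solution with $g=0$. By Proposition 6, it is given on $[t_1,\bar T]$ by $v=v[\Phi]$, with $\|\Phi\|_X\le C\delta$. Put
$$f(x,t)=u_y(x,-\ell,t)-1=-Q(x,-\ell,t).$$

**Step 1: analyticity in $x$.** Apply Proposition 7(a) from $0$ to $\sigma$, with $\psi=t-t_1$. By (W3), $[\Phi]_\sigma\le C\delta$. Hence

$$\sum_ke^{R|k|}\sup_z|(\nabla v)_k(z,t)|\le C\delta\qquad(t_2\le t\le T).\tag{11}$$

For the target, solve the stationary problem in the solid:
$$-\Delta v^\sharp=\partial_z\mathcal N(\nabla v^\sharp)\ \text{ on }-\ell<z<0,\qquad v^\sharp|_{z=-\ell}=0,\qquad v^\sharp|_{z=0}=\rho^\sharp .$$
The harmonic extension of the boundary data satisfies (11). The Dirichlet estimate in the proof of Lemma 4 holds for all $k$ when $p=0$. A contraction in the algebra norm of (11) therefore gives a solution $v^\sharp$ satisfying (11) on $[-\ell,0]$.

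Let $u^\sharp$ be the corresponding harmonic function on $-\ell<y<\rho^\sharp(x)$. Put $f^\sharp=u^\sharp_y(\cdot,-\ell)-1$, which is $O(\delta)$.

**Step 2: the radius grows across the solid.** By (11), $\rho$ and $Q^-=Q|_{z=0-}$ extend holomorphically to $|\operatorname{Im}x|<R$. They are continuous and $O(\delta)$ on the closure of this set.

Extend $u^-=\min(u,0)$ by zero to $y>L$. Integrating (3) over $z<0$ gives
$$c_-u_t^--\Delta u^-=(1-Q^-)\,\delta_0(y-\rho(x,t))\qquad(y>-\ell).$$
The normal derivative of the Dirichlet heat kernel of the half-line is
$$P(Y,s)=\frac{Y}{\sqrt{4\pi}\,s^{3/2}}e^{-Y^2/4s},\qquad\text{and}\qquad\int_0^\infty e^{-|k|^2s}P(Y,s)\,ds=e^{-|k|Y}.$$
For $k\ne0$ and $t\in[t_3,T]$, Duhamel's formula from time $t_2$ gives
$$f_k(t)=\int_0^{(t-t_2)/c_-}e^{-|k|^2s}\,\big[(1-Q^-)P(\ell+\rho,s)\big]_k(t-c_-s)\,ds+O(e^{-c|k|^2}).$$

Fix $\ell'\in(0,\ell)$ with $R+\ell'>L+\ell$. For small $\delta$ we have $\operatorname{Re}\,(\ell+\rho)^2\ge\ell'^2$ on $|\operatorname{Im}x|\le R$, so $|P(\ell+\rho,s)|\le CP(\ell',s)$ there. Shift $x$ to $x-iRk/|k|$ in the Fourier coefficient. This yields

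$$|f_k(t)|\le Ce^{-(R+\ell')|k|}\qquad(t_3\le t\le T).\tag{12}$$

The bound is trivial for $k=0$. The argument used only the solid phase, so (12) also holds for $f^\sharp$.

**Step 3: analyticity in $t$.** We use the parameter trick [15]. Take $\eta\in C_c^\infty((t_1,\bar T))$ with $\eta=1$ on $[t_2,T]$. For complex $\lambda$ with $|\lambda|<\lambda_0$, where $\lambda_0$ is small, solve
$$F=\mathcal N(\chi\nabla\mathcal SF)+\Phi+\frac{\lambda\eta'}{1+\lambda\eta'}\,M\partial_t\mathcal SF$$
by contraction in $X$. The Picard iterates are holomorphic in $\lambda$. So $v^\lambda=\mathcal SF$ and $\nabla v^\lambda$ are holomorphic in $\lambda$ and of size $O(\delta)$. By causality, $v^\lambda=v$ for $t\le t_1$.

For real $\lambda$, undoing the time change $t\mapsto t+\lambda\eta(t)$ turns $v^\lambda$ into a solution of (4) on $[t_1,\bar T]$ with zero source. Uniqueness for (1) gives $v^\lambda(t)=v(t+\lambda\eta(t))$. Cauchy's estimates then give

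$$|\partial_t^lf|\le C\delta\,l!\,\lambda_0^{-l}\qquad(t_2\le t\le T,\ l\ge0).\tag{13}$$

**Step 4: splicing.** Take cutoffs $\chi_1,\chi_2$ of Gevrey order $3/2$ such that

- $\chi_1$ is supported in $(t_3,T)$ and equals $1$ near $t_4$;
- $\chi_2$ is supported in $(t_4,\bar T)$ and equals $1$ near $T$.

Set $\tilde f=\chi_1f+\chi_2f^\sharp$. By (13), its Fourier transform in $(x,t)$ is bounded by $C\delta e^{-c|\tau|^{2/3}}$. By (12), it is also bounded by $Ce^{-(R+\ell')|k|}$. A weighted geometric mean gives $\gamma>0$ and $R_1>L+\ell$ with

$$|\hat{\tilde f}_k(\tau)|\le C\delta^\gamma e^{-R_1|k|-c|\tau|^{2/3}}.\tag{14}$$

**Step 5: solving sideways.** With $\Phi=0$, equation (4) is the system
$$v_z=Q+\mathcal R,\qquad Q_z=mv_t-\Delta_xv,\qquad \mathcal R=\frac{Q^2+|\nabla_xv|^2}{1-Q}.$$
We solve it for all $t\in\mathbb R$, with data $v=0$ and $Q=-\tilde f$ at $z=-\ell$.

Choose $L<L_1<L_2<L_3$ and $\alpha>0$ with $(1+\alpha)(L_3+\ell)<R_1$. Put
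$$\omega_0=|k|+(\max(c_+,c_-)|\tau|)^{1/2},\qquad\omega=\omega_0+\alpha\nu,\qquad V=(\nu\hat v,\hat Q).$$
Within one phase, with $\mu^2=|k|^2+ic_\pm\tau$, the linear propagator for $V$ over a distance $z$ is
$$\begin{pmatrix}\cosh\mu z&\nu\mu^{-1}\sinh\mu z\\ \nu^{-1}\mu\sinh\mu z&\cosh\mu z\end{pmatrix}.$$
Since $\nu\asymp1+|\mu|$ and $|\mu|\le\omega_0$, its norm is at most $Ce^{\omega_0z}$ for bounded $z\ge0$.

On an interval $[z_0,z_1]$ within one phase, and for $\zeta\ge z_1$, use the norm
$$\|V\|_\zeta=\sum_k\int\sup_{z_0\le z\le z_1}e^{(\zeta-z)\omega}|V|\,d\tau .$$
The weight $\omega$ is subadditive in $(k,\tau)$. Hence $\|\hat{\mathcal R}\|_\zeta\le C\|V\|_\zeta^2$ for small $V$, with the corresponding Lipschitz bound. The Duhamel term loses no derivative, because
$$\int_{z_0}^z\nu e^{-\alpha\nu(z-z')}dz'\le1/\alpha .$$
So Duhamel's formula defines a contraction whenever $\sum_k\int e^{(\zeta-z_0)\omega}|V(z_0)|\,d\tau$ is small. The solution is bounded by a constant times this quantity.

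By (14), this applies on $[-\ell,0]$ with $\zeta=L_3$. At $z=0$, add the jump $i\kappa\tau\hat v$ to $\hat Q$. The factor $\tau$ is absorbed by lowering $\zeta$ to $L_2$. Then solve on $[0,L_1]$.

We obtain a real Lipschitz solution $\tilde v$. Each of its derivatives in $(x,t)$ is $O(\delta^\gamma)$. By the system, so is each derivative involving $z$, within each phase. For small $\delta$, the associated temperature $\tilde u$ is defined on all of $\bar\Omega\times\mathbb R$. It solves (1) with the smooth control $\tilde g=\tilde u|_{y=L}-L$, and
$$\|\tilde g\|_{C^j}+\|\nabla(\tilde u-y)\|_\infty\le C\delta^\gamma,\qquad \tilde u_y|_{y=-\ell}=1+\tilde f .$$

**Step 6: gluing.** We claim that two solutions $u_1,u_2$ of the form in §2.1, with the same flux at the cold wall on an open time interval, coincide on that interval.

On $\{y<\min(\rho_1,\rho_2)\}$, their difference, extended by zero below the wall, solves a heat equation. It is therefore analytic in space, and so it vanishes. Since both temperatures increase strictly in $y$, this forces $\rho_1=\rho_2$. Then $h_1-h_2=c_+(u_1-u_2)$ throughout $\Omega$. So $u_1-u_2$ solves a heat equation in all of $\Omega$, and it vanishes by analyticity. This proves the claim.

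Thus $\tilde u=u$ near $t_4$. Comparing $\tilde u$ with its small time translates shows that $\tilde u$ is stationary near $T$. Comparing it with $u^\sharp$ in the solid shows that its interface is then $\rho^\sharp$.

Take $g=0$ for $t\le t_4$, $g=\tilde g$ on $[t_4,T]$, and $g=\tilde g(\cdot,T)$ afterwards. This control is smooth, and items 1–3 hold for small $\delta$. ∎

In one dimension only the mode $k=0$ occurs, and the same proof gives exact controllability in every time $T>0$.

## 6. Proof of Theorem 2

By Proposition 7(b), a solution that reaches $h^*$ must have been very analytic at earlier times. We construct initial states that violate this bound.

**Step 1: parameters.** Choose $t_1>0$ with $T_1:=t_1+T<T_*$. The control will act on $[t_1,T_1]$. Choose $b\in(0,\kappa/2)$ and $L_0<L$ with $T_1<bL_0$, and fix $\sigma_3\in(2/\kappa,1/b)$. Next choose $r>0$ with
$$2r<(\sigma_3-2/\kappa)t_1,\qquad\kappa r\le bL_0-T_1 .$$
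Finally choose $1/\kappa<\sigma_1<2/\kappa<\sigma_2<\sigma_3$ with

$$(\sigma_2-\sigma_1)(T_1+b\ell)\le r.\tag{15}$$

We write $[\cdot]$ for the norms with weight $\psi=t-bz$, and $[\cdot]'$ for those with weight $\psi'=\psi+r/\sigma_1$.

**Step 2: the initial states.** Let $k=(N,0,\dots,0)$ with $N$ large. By (6) and the intermediate value theorem, $D$ has a real zero $p=-\lambda_N$ with $\lambda_N=(2/\kappa+o(1))N$. The corresponding function $G=G_N$ satisfies $0\le G_N\le Ce^{-N|z|}$, because $\mu_\pm\ge N-C$. Put
$$v^{\rm lin}=e^{-2rN}\,\theta(Nt+1)\,e^{-\lambda_Nt}\,G_N(z)\cos Nx_1,$$
$$\Phi_N=e^{-2rN}\,N\theta'(Nt+1)\,e^{-\lambda_Nt}\,MG_N(z)\cos Nx_1 .$$
Then $v^{\rm lin}=\mathcal S\Phi_N$, and $\Phi_N$ is supported in $-1/N\le t\le0$. We have $|MG_N|\le C\min(1,e^{Nz})$ and $b\sigma_3<1$. Since $|\cdot|_A$ is invariant under dilations of time,
$$\|\Phi_N\|_{X^s}\le C_sN^{s+1}e^{-2rN},\qquad[\Phi_N]_{\sigma_3}\le CNe^{-2rN},\qquad[\Phi_N]'_{\sigma_1}\le CNe^{-rN}.$$

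Let $v^N=v[\Phi_N]$. The initial state is $h[\Phi_N](t_1)$. Since $\nabla v^N\to0$ in every $X^s$, and the equation expresses $z$-derivatives through the others, these states converge as the theorem asserts.

Proposition 7(a) gives $[\chi\nabla v^N]'_{\sigma_1}\le CNe^{-rN}$. Apply (10) to $v^N-v^{\rm lin}=\mathcal S\mathcal N(\chi\nabla v^N)$. At $z=0$ and $t=t_1$, this gives
$$|(\partial_{x_1}(v^N-v^{\rm lin}))_k|\le CN^2e^{-2rN}e^{-(\sigma_1t_1+r)N}.$$
At the same point, $|(\partial_{x_1}v^{\rm lin})_k|=\frac N2e^{-2rN-\lambda_Nt_1}$. By (15), $\sigma_1t_1+r>2t_1/\kappa$. So for large $N$,

$$|(\partial_{x_1}v^N)_k(0,t_1)|\ge e^{-2rN-\lambda_Nt_1}.\tag{16}$$

**Step 3: replacing the control by a source.** Suppose that a control with $|g|\le\varepsilon$ steers this state at time $t_1$ to $h^*$ at time $T_1$. Extend the solution by $h[\Phi_N]$ before $t_1$ and by $h^*$ after $T_1$. Below, $\varepsilon$ is small and fixed, $N$ is large, and constants are independent of $\varepsilon$, $N$ and $g$.

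Comparison with the steady temperatures $y\pm2\varepsilon$ gives $|u-y|\le2\varepsilon$ for $t\ge0$. So $u-y$ solves a heat equation in $\{y>2\varepsilon,\ t>0\}$.

Take $L_1\in(L_0,L)$ and a smooth function $\zeta(y)$ that equals $0$ for $y\le L_1$ and $1$ near $L$. Put
$$\tilde u=u-\theta(3t/t_1-1)\,\zeta(y)\,(u-y),\qquad\tilde h=h+c_+(\tilde u-u).$$
Then $\tilde u=\beta(\tilde h)$, and $\tilde u$ has the uncontrolled wall values. On $\{y\ge L_0/2,\ t\ge t_1/4\}$, the function $\tilde u-y$ is $O(\varepsilon)$ in every $C^j$. This follows from interior estimates for the heat equation, together with odd reflection across $y=L$ for $t<t_1$, where $g=0$.

Hence $e=\tilde h_t-\Delta\tilde u$, considered for $t>0$, is smooth and $O(\varepsilon)$ in every $C^j$. It is supported in $\{y\ge L_1,\ t_1/3\le t\le T_1\}$. Since $\tilde u_y\ge\frac12$ on $\{y\ge L_0/2,\ t\ge t_1/4\}$, the formula
$$\Phi^g(x,\tilde u(x,y,t),t)=-\int_{-\ell}^ye(x,y',t)\,dy'$$
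defines a smooth function $\Phi^g$. It is supported in $\{z\ge L_0,\ t_1/3\le t\le T_1\}$, and $\|\Phi^g\|_X\le C\varepsilon$.

Let $\Phi=\Phi_N+\Phi^g$, $v=v[\Phi]$ and $\bar h=h[\Phi]$. On $[0,\bar T]$, both $\tilde h$ and $\bar h$ solve (5) with source $\Phi^g$. By causality they agree at $t=0$. Since $\Phi^g$ is Lipschitz in $z$, (2) gives
$$\tfrac12\tfrac d{dt}\|\tilde h-\bar h\|_{-1}^2\le-c\|\tilde u-\bar u\|_{L^2}^2+C\|\tilde u-\bar u\|_{L^2}\|\tilde h-\bar h\|_{-1}\le C\|\tilde h-\bar h\|_{-1}^2 .$$
So $\tilde h=\bar h$ on $[0,\bar T]$.

In particular, $v$ and $v^N$ have the same interface at time $t_1$, and $v=0$ on $[T_1,\bar T]$. Cutting $v$ off smoothly inside that interval gives another small solution of (7). By uniqueness, $v=0$ for all $t\ge T_1$. By causality, $v=0$ for $t\le-1$. Thus $v$ is compactly supported in time.

**Step 4: the contradiction.** On the support of $\Phi^g$ we have $\psi\le\psi'\le T_1-bL_0+\kappa r\le0$. By (W3) and Step 2,
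$$[\Phi]'_{\sigma_1}+[\Phi]_{\sigma_3}\le C\varepsilon .$$
Put $U=\nabla v$. Proposition 7(a) gives $[U]'_{\sigma_1}\le C\varepsilon$.

By (15), $\sigma_2\psi-\sigma_1\psi'=(\sigma_2-\sigma_1)\psi-r\le0$ on the support of $U$. So (W2) and (W3) give
$$[U]_{\sigma_2}\le[U]'_{\sigma_1}\le C\varepsilon .$$
Proposition 7(b) now applies and yields $[U]_{\sigma_3}\le C\varepsilon$.

On the other hand, (16) gives
$$[U]_{\sigma_3}\ge\exp\big(\sigma_3Nt_1-2rN-\lambda_Nt_1\big),$$
which tends to infinity with $N$ by the choice of $r$. So no such control exists for large $N$. ∎

## 7. Proof of Theorem 3

Suppose that the convergence holds. By comparison, $h\ge0$. For each $t_0$, the function $\min(h(t_0),\kappa)$ is a stationary solution with zero temperature. Hence $h(t)\ge\min(h(t_0),\kappa)$ for $t\ge t_0$. Letting $t\to\infty$ shows that $h=u=0$ in $\{y<0\}$ at all times.

We use a harmonic moment, as Richardson did for Hele-Shaw flow [18]. For $y\ge0$, let
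$$\varphi=L-y-N^{-1}\sinh(N(L-y))\cos Nx_1,$$
and extend $\varphi$ smoothly so that it vanishes near $y=-\ell$. It is harmonic in $\{y>0\}$ and vanishes at $y=L$. Therefore
$$\frac d{dt}\int_\Omega h\varphi=-\int_{\mathbb T^n}g\,\varphi_y|_{y=L}\,dx=\int_{\mathbb T^n}g\,(1-\cos Nx_1)\,dx\ge0 .$$
Compare $t=0$ with $t\to\infty$, and write $\langle\cdot\rangle$ for the mean in $x$. We obtain
$$0\le\Big\langle\int_0^{s+a\cos Nx_1}\varphi\,dy\Big\rangle\le\frac{L^2}2-\frac{\sinh N(L-s)}{N^2}\,\big\langle\cos Nx_1\,\sinh(Na\cos Nx_1)\big\rangle .$$
The last mean is at least $Na/2$. Hence $a\le NL^2/\sinh N(L-s)$, contrary to the hypothesis. ∎
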